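# The Erdős matching conjecture and its rainbow form hold for all large matchings, uniformly in the edge size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $t_0$ such that the Erdős matching conjecture holds for matchings of every size $t\ge t_0$, for all edge sizes $k$ and all $n\ge kt$. In the same range we prove the stronger rainbow conjecture of Aharoni–Howard and Huang–Loh–Sudakov. The main new tools are a packing lemma, derived from the Ehrhard–Borell inequality, whose error does not depend on $k$, and a sharp tail inequality for infinitely divisible laws.

## 1. Introduction

For $n\ge kt$ put
$$M(n,k,t)=\max\left\{\binom{kt-1}{k},\ \binom nk-\binom{n-t+1}{k}\right\}.$$
The two terms count the *clique* $\binom{[kt-1]}k$ and the *cover*, which consists of all $k$-subsets of $[n]$ meeting $[t-1]$. Erdős [7] conjectured in 1965 that any family of more than $M(n,k,t)$ sets in $\binom{[n]}k$ has $t$ pairwise disjoint members. Aharoni and Howard, and independently Huang, Loh and Sudakov [11, Conjecture 1.3], conjectured more: any $t$ families of this size have a *rainbow matching*, that is, pairwise disjoint sets, one from each family.

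**Previous results.** Erdős's conjecture is known for $t=2$ (Erdős–Ko–Rado), for $k=2$ (Erdős–Gallai) and for $k=3$ (Frankl); see [6] for the history. For general $k$ it is known in the following ranges.

| Range | Authors |
|---|---|
| $n>3k^2t$ | Huang, Loh and Sudakov [11] |
| $n\ge(2t-1)k-t+1$ | Frankl [8] |
| $n\ge\frac{5k-2}{3}(t-1)$, with $t$ above an absolute constant | Frankl and Kupavskii [9] |
| $n<(k+\frac1{100k})t$, with $t-1>101k^3$ | Kolupaev and Kupavskii [13] |
| $n\ge(k+0.6)(t-1)$, with $k\ge5$ and $t\ge t_0(k)$ | Cao, Liu and Zhang [5] |
| all $n\ge kt$, with $t\ge t_0(k)$ | Chi, Sun and Wang [6] |

The last two results use hypergraph regularity and need $k$ fixed as $t$ grows. For any given large $t$ and large $k$, essentially the whole range $kt<n<\frac53kt$ remained open.

The rainbow conjecture is known for $k=2$ (Meshulam, see [11]), for $k=3$ and large $n$ [10], and for $n>3k^2t$ [11]. It is also known for $n\ge Ckt$ [12], where one can take $C$ about $3e$ when $t$ is large [14], and for $n>2kt$ with $t\ge t_0(k)$ [16].

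**New results.**

**Theorem 1.** *There is an absolute constant $t_0$ with the following property. Let $t\ge t_0$, $k\ge1$ and $n\ge kt$. If $\mathcal F_1,\dots,\mathcal F_t\subseteq\binom{[n]}k$ each have more than $M(n,k,t)$ members, then they have a rainbow matching.*

**Corollary 2.** *The Erdős matching conjecture holds for all $t\ge t_0$, all $k$ and all $n\ge kt$.*

Since $t_0$ does not depend on $k$, we may let $k\to\infty$ with $t$ fixed. Let $\mu_{1/t}$ be the law of a random subset of $[m]$ containing each element independently with probability $1/t$.

**Corollary 3.** *Let $t\ge t_0$. If $\mathcal U_1,\dots,\mathcal U_t\subseteq2^{[m]}$ satisfy $\mu_{1/t}(\mathcal U_j)>1-(1-1/t)^{t-1}$ for all $j$, then they have a rainbow matching. The bound is sharp.*

*Proof.* Take $n=(k+1)t$ and $\mathcal F_j=\{A\in\binom{[n]}k:A\cap[m]\in\mathcal U_j\}$. As $k\to\infty$, the density of $\mathcal F_j$ tends to $\mu_{1/t}(\mathcal U_j)$. By (2) below, $M(n,k,t)/\binom nk\to1-(1-1/t)^{t-1}$. Now apply Theorem 1. The sets meeting $[t-1]$ show sharpness. ∎

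In the language of fair division, the $1/e$-quantile share is therefore feasible for any $t\ge t_0$ agents with monotone valuations. For $t<t_0$ the union bound handles the quantile $1/t_0$, so some fixed positive quantile is feasible for every number of agents. Such conclusions were obtained in [2, 20] assuming the rainbow conjecture.

Our proof uses compactness and gives no numerical value of $t_0$. It does not settle the conjectures for $t<t_0$.

**Outline.** After shifting, a matching is a choice of sets whose counting functions sum to at most the identity. Away from the two ends of $[n]$, these functions are nearly Gaussian. The Ehrhard–Borell inequality then packs them with an error independent of $k$ (§3). At the ends only a bounded number of constraints remain, so linear duality applies, as in [1]. It produces an infinitely divisible random variable, for which we prove a sharp tail bound with equality cases (§4). It follows that most families in a counterexample are close to the cover or to the clique (§5). Sections 6 and 7 exclude both possibilities.

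**Quoted results.** Besides standard facts, we use the following. Here $\gamma$ is standard Gaussian measure and $\Phi$ is the normal distribution function.

**(A)** (Ehrhard–Borell inequality [4]; see also [3].) If $G,H\subseteq\mathbb R^d$ are $\sigma$-compact sets of positive measure, then
$$\Phi^{-1}(\gamma(G+H))\ge\Phi^{-1}(\gamma(G))+\Phi^{-1}(\gamma(H)).$$

**(B)** A hypergeometric variable $\xi$ is distributed as a sum of independent Bernoulli variables [19]. Hence, by Rio [18, Theorem 4.1], it can be coupled with a standard normal $g$ so that $\mathbb E(\xi-\mathbb E\xi-g\sqrt{\operatorname{Var}\xi})^2$ is at most an absolute constant.

**(C)** (Chi–Sun–Wang [6, Theorem 1.2].) Let $k\ge2$ and $0<x<1/k$. If $X_1,\dots,X_k\ge0$ are i.i.d. with mean at most $x$, then
$$\mathbb P(X_1+\dots+X_k\ge1)\le\max\{1-(1-x)^k,(kx)^k\}.$$
Equality is possible only for the laws $(1-x)\delta_0+x\delta_1$ and $(1-kx)\delta_0+kx\delta_{1/k}$.

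We use (C) only for bounded $k$. The proof for large $k$ does not depend on it.

## 2. Reductions

Write $\mu(\mathcal F)$ for the density of a uniform family, and put $A(\ell)=|A\cap[\ell]|$. A family is *shifted* if it is closed under replacing an element of a set by a smaller element outside that set.

**Lemma 4.** *Let $\mathcal F_1,\dots,\mathcal F_t\subseteq\binom{[n]}k$ be shifted. If there are $A_j\in\mathcal F_j$ with*
$$\sum_jA_j(\ell)\le\ell\quad\text{for all }\ell,\tag{1}$$
*then there is a rainbow matching inside $[kt]$.*

*Proof.* List the $kt$ elements of the sets $A_j$, with multiplicity, in nondecreasing order. By (1), the $i$th entry is at least $i$. Replace it by $i$. ∎

Disjoint sets always satisfy (1), and (1) is automatic for $\ell\ge kt$.

Suppose that Theorem 1 is false, and take a sequence of counterexamples with $t\to\infty$. The case $k=1$ is trivial, so $k\ge2$. If $n\ge(k+1)t$, the cover is at least as large as the clique, because
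$$\binom nk-\binom{n-t+1}k\ge(t-1)\binom{kt-1}{k-1}=\binom{kt-1}k.\tag{2}$$

If $n\ge(k+2)t$, put $k'=\lfloor n/t\rfloor-1$ and replace each $\mathcal F_j$ by the family of $k'$-sets containing one of its members. By the Kruskal–Katona theorem, the new family omits fewer than $\binom{n-t+1}{k'}$ sets. By (2), we still have a counterexample.

Simultaneous shifting preserves sizes and the absence of a rainbow matching [11, Lemma 2.1]. Passing to a subsequence, we may therefore assume the following.

> **Standing assumption.** The families $\mathcal F_j$ are shifted counterexamples, with $t\to\infty$ and $n=kt+r$. Here $0\le r<2t$ and $r/t\to\rho$. Either $k\ge2$ is constant or $k\to\infty$.

We pass to further subsequences freely. The limit of $M(n,k,t)/\binom nk$ is
$$M=\begin{cases}\max\{e^{-\rho},\,1-1/e\}&\text{if }k\to\infty,\\[2pt] \max\{(\frac k{k+\rho})^k,\,1-(1-\frac1{k+\rho})^k\}&\text{if $k$ is constant.}\end{cases}$$

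## 3. A Gaussian packing lemma

For $A\in\binom{[L]}h$ put $W_A(\ell)=A(\ell)-h\ell/L$.

**Lemma 5.** *For each $\delta>0$ there is $K(\delta)\ge1$ with the following property. Let $t\ge2$ and $L\ge16t$ be integers. Consider finitely many, and at least two, families $\mathcal A_j\subseteq\binom{[L]}{h_j}$ with $|h_j-L/t|\le\sqrt{L/t}$. Let $0<\varepsilon_j<\mu(\mathcal A_j)$ and $R=\sum_j\varepsilon_j^{-1/2}$. If*
$$\sum_j\Phi^{-1}(\mu(\mathcal A_j)-\varepsilon_j)>\delta R,$$
*then there are $A_j\in\mathcal A_j$ with $\sum_jW_{A_j}(\ell)\le K(\delta)R$ for all $\ell$.*

*Proof.* All implicit constants in this proof are absolute. We first construct a weak coupling of Komlós–Major–Tusnády type.

*Blocks.* Let $m$ be maximal with $2tm^3\le L$. For $1\le i<m$, let $I_{2i-1}=(t(i-1)^3,ti^3]$ and let $I_{2i}$ be its mirror image in $[L]$. Let $I_{2m-1}$ be the remaining central block. The *level* of $I_u$, and of its points, is $i=\lceil u/2\rceil$. The sizes $|I_u|$ are nondecreasing and of order $ti^2$. Put $n_u=\sum_{v\ge u}|I_v|$.

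Let $A$ be a uniform $h$-subset of $[L]$, where $|h-L/t|\le\sqrt{L/t}$. Define
$$\xi_u=|A\cap I_u|,\qquad P_u=\frac1{n_u}\sum_{v\ge u}\xi_v,\qquad\eta_u=\xi_u-|I_u|P_u.$$
Then $\eta_{2m-1}=0$ and $P_{u+1}=P_u-\eta_u/n_{u+1}$. The zero-sum vector $x_u=\xi_u-h|I_u|/L$ and the vector $(\eta_u)_{u\le2m-2}$ determine each other by
$$x_u=\eta_u-|I_u|\sum_{v<u}\frac{\eta_v}{n_{v+1}},\qquad \eta_u=x_u-\frac{|I_u|}{n_u}\sum_{v\ge u}x_v.\tag{3}$$

For $\ell\in I_u$ of level $i$, let $\ell^*=t(i-1)^3$ if $u$ is odd, and $\ell^*=L-t(i-1)^3$ if $u$ is even. Up to sign, $W_A(\ell^*)$ is a sum of some of the $x_v$ with $v\le2i-2$. By (3),
$$W_A(\ell^*)=\sum_{v\le2i-2}c_v(\ell)\eta_v,\qquad|c_v(\ell)|\le1,$$
with coefficients independent of $A$ and $h$.

*Coupling.* Let $u\le2m-2$. Given the earlier counts, $\eta_u$ is a centered hypergeometric variable with variance $P_u(1-P_u)w_u$, where
$$w_u=|I_u|\frac{n_u-|I_u|}{n_u-1}\in\big[|I_u|/2,\ |I_u|\big].$$
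Apply (B) successively to these conditional laws. This gives independent standard normals $g_u$.

Put $p=1/t$ and $\sigma_u^2=p(1-p)w_u$. We have $\mathbb E(P_u-p)^2\le3p/n_u$, and
$$\big|\sqrt{P_u(1-P_u)}-\sqrt{p(1-p)}\big|\le|P_u-p|/\sqrt{p(1-p)}.$$
Hence $e_u=\eta_u-\sigma_ug_u$ satisfies $\mathbb Ee_u^2=O(1)$.

Let $D_u=\max_{\ell\in I_u}|W_A(\ell)-W_A(\ell^*)|$. Split $I_u$ into at most three intervals of length at most $L/2$. By exchangeability and Doob's inequality for the martingale $W_A(\ell)/(L-\ell)$, we get $\mathbb ED_u^4=O(u^4)$. Therefore
$$Q^2=\sum_ue_u^2u^{-1.8}+\Big(\sum_uD_u^4u^{-5.6}\Big)^{1/2}$$
has bounded expectation. Also $D_u\le Qu^{1.4}$ and, by Cauchy–Schwarz, $\sum_{v\le u}|e_v|\le Qu^{1.4}$.

Set $\Gamma_g(\ell)=\sum_vc_v(\ell)\sigma_vg_v$. This is linear in $g$ and does not depend on $h$. By Markov's inequality, there is an absolute $C_0$ such that, with probability at least $1-\varepsilon$,
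$$W_A(\ell)\le\Gamma_g(\ell)+C_0\varepsilon^{-1/2}i^{1.4}\quad\text{for all $i$ and all $\ell$ of level }i.\tag{4}$$

*A drift of bounded cost.* In (3) take $x_{2i-1}=-x_{2i}=i^{1.44}-(i-1)^{1.44}$ for $i<m$, and $x_{2m-1}=0$. Then $|\eta_u|\le|x_u|$. The vector $g^\circ=(\eta_u/\sigma_u)$ satisfies $\Gamma_{g^\circ}(\ell)=(i-1)^{1.44}$ at level $i$. Its squared norm is $O(\sum_ii^{0.88-2})$, so $\|g^\circ\|\le C_1$ for an absolute $C_1$.

*Conclusion.* Let $G_j$ be the closed set of those $g$ for which (4) holds with $\varepsilon=\varepsilon_j$ for some $A\in\mathcal A_j$. Then $\gamma(G_j)\ge\mu(\mathcal A_j)-\varepsilon_j$.

Put $z=-\delta Rg^\circ/C_1$. By the Neyman–Pearson lemma, translation by $z$ lowers $\Phi^{-1}\circ\gamma$ by at most $\|z\|\le\delta R$. So (A) and the hypothesis give
$$\gamma(z-G_1)+\gamma\Big(\sum_{j\ne1}G_j\Big)>1.$$
These two sets therefore meet, and $z\in\sum_jG_j$. Summing the corresponding inequalities (4) gives sets $A_j\in\mathcal A_j$ with
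$$\sum_jW_{A_j}(\ell)\le R\,\sup_{i\ge1}\big(C_0i^{1.4}-\delta(i-1)^{1.44}/C_1\big).$$
The supremum is finite and depends only on $\delta$. ∎

We use the lemma as follows. Given an integer $C$, the *ends* of the ground set are its first $Ct$ and last $Ct$ points, and the rest is the *middle*. The *trace* of a set is its intersection with the ends. The members of a family with a given trace form a uniform family on the middle. We call its density the *conditional density* of that trace.

**Observation 6.** *Suppose that $\sum_jA_j(\ell)\le\ell-Kt$ at both boundaries of the middle, and that the functions $W$ of the middle parts of the $A_j$ sum to at most $Kt$. Then (1) holds throughout the middle.*

Indeed, on the middle, $\sum_jA_j(\ell)-\ell$ equals the linear interpolation of its boundary values plus the sum of the functions $W$.

## 4. A sharp inequality for infinitely divisible laws

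**Theorem 7.** *Let $Z\not\equiv0$ be an integrable, infinitely divisible random variable with mean zero. Suppose that its Lévy measure is supported on $[-a,\infty)$.*

1. *If $a=0$, then $\mathbb P(Z\ge0)\le1-1/e$. Equality holds only if $Z\sim c(\mathrm{Poi}(1)-1)$ for some $c>0$.*
2. *If $a>0$ and $N\sim\mathrm{Poi}(\rho)$ is independent of $Z$, then $\mathbb P(Z\ge aN)<\max\{e^{-\rho},1-1/e\}$.*

We build on the "safe moves" in Milojević and Sudakov's proof [17] of Feige's inequality, which they credit to work of Ling [15] and Han. Inequality (8) below is the analogue of their bound. It is slightly too weak for part 2, and (9) supplies the missing gain. Step 1 in the proof of part 2 adapts an idea from [6].

### Tilting, and the proof of part 1

Let $U$ be integrable and infinitely divisible, with Lévy measure $\Lambda$ supported on $(-\infty,1]$. Suppose that $D=\{U>0\}$ has positive probability, and put
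$$p=\mathbb P(D),\qquad m=\mathbb E[U\mid D],\qquad b=m-\mathbb EU\ge0.$$
Write $U=\mathbb EU+X+Y$ with $X$ and $Y$ independent and centered. Here $Y$ carries the positive jumps, while $X$ carries the negative jumps and the Gaussian part, whose variance we call $\sigma^2$.

For Lipschitz $\varphi$, the standard covariance identity reads
$$\mathbb E[Y\varphi(U)]=\int_{z>0}z\,\mathbb E[\varphi(U+z)-\varphi(U)]\,\Lambda(dz).\tag{5}$$
If $X$ has finite variance, it satisfies the same identity with the integral over $z<0$ and the extra term $\sigma^2\mathbb E\varphi'(U)$. Taking $\varphi(u)=u_+$ gives
$$\mathbb E[XU\mid D]\le\operatorname{Var}X.\tag{6}$$

For $\tau\ge0$, let $U_\tau$ have the law of $U$ under the measure with density proportional to $e^{\tau X}$. This *tilt* multiplies the negative part of $\Lambda$ by $e^{\tau z}$ and leaves $\sigma$ and $Y$ unchanged. The variance of $U_\tau$ is finite for $\tau>0$ and nonincreasing in $\tau$.

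With $X$ recentered at each $\tau$, differentiation in $\tau$ gives
$$(\mathbb EU_\tau)'=\operatorname{Var}X,\qquad(\log p)'=\mathbb E[X\mid D]\ge0,\qquad m'=\operatorname{Cov}(X,U\mid D).$$
Thus (6) becomes
$$0\le m(\log p)'\le-b'.\tag{7}$$

To prove part 1, take $U=-Z$. Then $Y=0$, so $m'=\operatorname{Var}(U\mid D)\ge0$, and $p\to1$ as $\tau\to\infty$. Integrating (7) gives
$$m(0)\log\frac1{p(0)}\le\int_0^\infty m(\log p)'\,d\tau\le b(0)=m(0).$$
Hence $\mathbb P(Z<0)\ge1/e$.

The first inequality is strict unless $U$ equals a constant $c$ on $D$. In the case of equality, therefore, $Z+c$ is nonnegative and infinitely divisible, has an atom of mass $1/e$ at $0$, and has no mass in $(0,c)$. So it is compound Poisson with total intensity $1$ and all jumps at least $c$. Its mean is $c$, so every jump equals $c$. This proves part 1.

### Two bounds with jumps of both signs

**Lemma 8.** *Let $U,p,m,b$ be as above. If $m>1$, then*
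$$p\ge(1-1/m)^b.\tag{8}$$
*If $m>2.9$ and $p>1/3$, then*
$$\log\frac1p\le\frac bm+\frac{J(b)}{m^2},\qquad\text{where }J(b)=\int_0^b(0.63-0.08s)_+\,ds.\tag{9}$$

*Proof.* The hypotheses are open conditions, and the conclusions are continuous in $(p,m,b)$. Subtract from $U$ a small positive constant that is not an atom of $U$, then tilt slightly, then add a small independent Gaussian. This changes $(p,m,b)$ arbitrarily little. So we may assume that $\sigma>0$ and that the variance is finite.

Consider the *states* $U_\tau+v$ with $\tau,v\ge0$. The quantities $p,m,b$ are continuous in $(\tau,v)$, and $p$ is nondecreasing in both. The mean is at least $\mathbb EU+\sigma^2\tau+v$ and the variance is bounded. Hence $p\to1$ as $\tau+v\to\infty$.

*Every state has a move that increases $m$.* If $\operatorname{Cov}(X,U\mid D)>0$, the move is a small tilt. Otherwise
$$I:=\operatorname{Cov}(Y,U\mid D)\ge\operatorname{Var}(U\mid D)>0.$$
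Put $w=\operatorname{Var}Y=\int_{z>0}z^2\Lambda(dz)$, and let $\tilde p,\tilde m,\tilde b$ be the parameters of $U+z$.

Apply (5) to $\varphi(u)=(u-m)1_{u>0}$, which becomes Lipschitz after averaging over the Gaussian part. This gives
$$pI=\int_{z>0}z\,\tilde p\,(\tilde m-m)\,\Lambda(dz).$$
So some $z\in(0,1]$ satisfies
$$\tilde m-m\ge z\cdot\frac p{\tilde p}\cdot\frac Iw>0.\tag{10}$$
The move is translation by this $z$. Put $\Delta=b-\tilde b=z-(\tilde m-m)$. Since $m-\Delta=\mathbb E[U\mid U>-z]\le mp/\tilde p$, we have
$$p/\tilde p\ge1-\Delta/m,\qquad0\le\Delta\le1.\tag{11}$$

*For a translation move with $p\ge1/3$, we have $I/w\ge1/8$.* Let $U'$ have the law of $U$ given $D$, and put $\varphi(u)=\mathbb E(u-U')_+$. This function is convex, vanishes for $u\le0$, and has right derivative $\mathbb P(U'\le u)$. By (5), $\mathbb E[Y\varphi(U)]\ge wp/2$.

On $D$ we have $2\varphi(U)=U-m+\psi(U)$, where $\psi(u)=\mathbb E|u-U'|$. Moreover $\mathbb E[\psi(U)^2\mid D]\le2\operatorname{Var}(U\mid D)\le2I$. Cauchy–Schwarz now gives
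$$wp\le pI+\sqrt{2wpI}.$$
Thus $1\le I/w+\sqrt{6I/w}$, which forces $I/w\ge1/8$.

*Potentials.* Let $m_0$ be the initial value of $m$. For (8) put $H=-b\log(1-1/m_0)$, and for (9) put $H=b/m+J(b)/m^2$. We claim that $\Theta=\log(1/p)-H$ does not decrease in a move from a state with $m\ge m_0$.

In both cases $\partial_bH\ge1/m$ and $\partial_mH\le0$, so (7) proves the claim for tilts. For translations with the first $H$, use (11) and $1-\Delta/m_0\ge(1-1/m_0)^\Delta$.

For translations with the second $H$, (10) and (11) give $\tilde m-m\ge0.08z$. Hence $\Delta\le0.92z$, and
$$m^2\Big(\frac1m-\frac1{\tilde m}\Big)\ge0.08z\cdot\frac{2.9}{2.98}\ge0.08\Delta.$$
It follows that
$$m^2(H-\tilde H)\ge m\Delta+0.08\Delta\tilde b+J(b)-J(\tilde b)\ge m\Delta+0.63\Delta-0.04\Delta^2.$$
On the other hand, $\Delta/m\le0.92/2.9$, so
$$m^2\log(\tilde p/p)\le-m^2\log(1-\Delta/m)\le m\Delta+0.644\Delta^2.$$
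Since $0.684\cdot0.92<0.63$, the claim follows.

Let $\Theta_0$ be the initial value of $\Theta$. The set of $(\tau,v)$ with $m\ge m_0$ and $\Theta\ge\Theta_0$ is closed and nonempty. By the claim, $\tau+v$ has no maximum on it, so it is unbounded. On this set $\Theta_0\le\log(1/p)$, and the right side tends to $0$ as $\tau+v\to\infty$. Hence $\Theta_0\le0$, which is (8) or (9) respectively. ∎

### Proof of part 2

Scale so that $a=1$. Let $\rho_*=-\log(1-1/e)=0.458675\ldots$. As a function of $\rho$, $\mathbb P(Z\ge N)$ is nonincreasing and $e^\rho\,\mathbb P(Z\ge N)$ is nondecreasing. It therefore suffices to treat $\rho=\rho_*$.

Let $U=N-Z$, with parameters $p$, $m$ and $b=m-\rho$. Suppose for contradiction that $p\le1/e$.

**Step 1: $m>2.9$.** Put $p_j=\mathbb P(Z<j)$, $\pi_j=\mathbb E(j-Z)_+$ and $m_j=\pi_j/p_j$. The assumption $\mathbb P(Z\ge N)\ge e^{-\rho}$ says that
$$0<p_0\le\sum_{j\ge1}\frac{\rho^j}{j!}(1-p_j).\tag{12}$$
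Since $\sum_{j\ge1}(1-p_j)\le\mathbb EZ_+=\pi_0$, this gives $m_0\ge1/\rho>2$. By (8) applied to $-Z$,
$$p_0\ge(1-1/m_0)^{m_0}\ge1/4.$$

By (12), $p_1<1$, so $s:=m_1>1$. By (8) applied to $1-Z$,
$$p_1\ge\phi(s):=(1-1/s)^{s-1}.$$
Also $\pi_0\ge\pi_1-p_1=(s-1)p_1\ge s(1-1/s)^s$. Consequently $p_0\ge(1-1/s)^s$: use the bound above if $m_0\ge s$, and $p_0=\pi_0/m_0$ otherwise.

Next, $\sum_{j\ge2}(1-p_j)\le\mathbb E(Z-1)_+=sp_1-1$. Substituting this into (12) gives
$$p_0+p_1(\rho-s\rho^2/2)\le\rho-\rho^2/2<0.3535.\tag{13}$$
The function $\phi$ is decreasing, with $\phi(2.6)>0.459$ and $\phi(3)=4/9$. The function $B(s)=1-1/s+\rho-s\rho^2/2$ is increasing on $(1,3]$, and there the left side of (13) is at least $\phi(s)B(s)$. So that left side is at least

- $1/4+0.459\cdot0.227>0.354$ if $s\le2.2$;
- $0.459\,B(2.2)>0.459\cdot0.772>0.354$ if $2.2\le s\le2.6$;
- $\frac49B(2.6)>\frac49\cdot0.8>0.355$ if $2.6\le s\le3$.

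Hence $s>3$. By convexity, $\pi_j\ge\pi_1+(j-1)p_1$ for all $j$. Therefore
$$pm=\mathbb E\pi_N\ge\phi(s)(s-1+\rho)=\Big(1-\frac1s\Big)^s\Big(s+\rho+\frac\rho{s-1}\Big)\ge\frac49(2+\rho),$$
because both factors in the product increase for $s\ge3$. Since $p\le1/e$, we get $m>2.9$.

**Step 2.** By (8),
$$\log\frac1p\le(m-\rho)\Big(\frac1m+\frac2{3m^2}\Big)<1.08<\log3.$$
So (9) applies. Since $\log(1/p)\ge1$, it gives $J(b)\ge\rho m=\rho b+\rho^2$. But
$$J(b)-\rho b\le\frac{(0.63-\rho)^2}{0.16}<0.19<\rho^2.$$
This contradiction proves Theorem 7. ∎

## 5. Stability

**Proposition 9.** *Under the standing assumption, one of the following holds along a subsequence.*

- **Cover case:** *$\rho>0$ and $\frac1t\sum_j\mu\{A\in\mathcal F_j:A\cap[t-1]=\emptyset\}\to0$.*
- **Clique case:** *$\rho\le\frac12$ and $\frac1t\sum_j\mu\{A\in\mathcal F_j:A\not\subseteq[kt-1]\}\to0$.*

If $\rho=0$, the clique has density $1-o(1)$ and the clique case holds. Assume from now on that $\rho>0$. We use the following form of duality.

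**Lemma 10.** *Fix $d$, $B$ and $\eta>0$, and let $t$ be large. Let $V_1,\dots,V_t\subseteq[-B,B]^d$ be finite and nonempty. Suppose that no sum $\sum_jv_j$ with $v_j\in V_j$ has all coordinates positive. Then some nonzero $\lambda\in[0,\infty)^d$ satisfies*
$$\sum_j\max_{v\in V_j}\lambda\cdot(v-\eta\mathbf1)\le0.$$

*Proof.* Suppose that $\frac1t\sum_j\operatorname{conv}V_j$ contains a point with all coordinates at least $\eta$. Choose the $v_j$ independently, with the corresponding means. By Chebyshev's inequality, their sum has all coordinates positive with positive probability, a contradiction. So this compact convex set is disjoint from $\eta\mathbf1+[0,\infty)^d$, and a separating hyperplane gives $\lambda$. ∎

### Proof of Proposition 9 when $k\to\infty$

**The constraints.** Fix a small $\varepsilon>0$ with $1/\varepsilon$ an integer. Put $K=K(\varepsilon^{3/2})\varepsilon^{-1/2}$. Choose an integer $C\ge3$ with $(K+2)/\sqrt{C-1}\le\varepsilon$, and use ends of length $Ct$. Put $q=C/\varepsilon$ and $i_0=\lfloor\rho/\varepsilon\rfloor-1$.

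For a trace $T$ and $i\le q$, let $x_i$ and $y_i$ count its elements among the first and the last $\lfloor i\varepsilon t\rfloor$ points of $[n]$, respectively. Let $a_j(T)$ be its conditional density in $\mathcal F_j$. Call $T$ *admissible for $j$* if
$$x_1=0,\qquad|T|\le2C/\varepsilon,\qquad a_j(T)\ge2\varepsilon.$$
For a uniform $k$-set, each of the first two conditions fails with probability at most $\varepsilon$. Hence admissible traces exist. For these traces put $u_j(T)=\Phi^{-1}(a_j(T)-\varepsilon)$.

Assign to each admissible trace the vector with coordinates
$$(i-1)\varepsilon-x_i\quad(2\le i\le q),\qquad y_i-(i+2)\varepsilon+\rho\quad(i_0\le i\le q),$$
$$C-K-x_q,\qquad y_q-C-K,\qquad u_j(T)-\varepsilon.$$
Suppose that $t$ is large and that some admissible $T_1,\dots,T_t$ give a sum with all coordinates positive.

- The first group of coordinates, together with $x_1=0$, gives (1) for $\ell\le Ct$.
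- For $\ell=n-\ell'$, condition (1) asks that the sets have at least $\ell'-r$ elements in total among the last $\ell'$ points. This is trivial for $\ell'\le i_0\varepsilon t$, as $i_0\varepsilon t\le r$. The second group gives it for the remaining $\ell'\le Ct$.
- The last coordinate lets us apply Lemma 5 to the middle, with $\varepsilon_j=\varepsilon$ and $\delta=\varepsilon^{3/2}$. Its size hypotheses hold because $k\to\infty$ and the traces are bounded. The two preceding coordinates and Observation 6 then give (1) in the middle.

By Lemma 4 this is impossible. So Lemma 10 applies, and we take $\eta=\varepsilon/2$.

**The dual variables.** Call the multipliers $\alpha_i,\beta_i,\alpha_*,\beta_*,\sigma$, in the order of the coordinates. Define nonincreasing functions on $(0,\infty)$ by
$$f=\sum_i\alpha_i1_{(0,i\varepsilon]}+\alpha_*1_{(0,C]},\qquad g=\sum_i\beta_i1_{(0,i\varepsilon]}+\beta_*1_{(0,C]}.$$
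Normalize so that
$$\int_0^1f+\Big(\int_1^\infty f^2\Big)^{1/2}+\Big(\int_0^\infty g^2\Big)^{1/2}+\sigma=1.\tag{14}$$
Then $\alpha_*,\beta_*\le(C-1)^{-1/2}$. Since $g$ is constant on $(0,i_0\varepsilon]$, we also have $g(0+)=O_\rho(1)$. Put
$$S(T)=\sum_i\alpha_i(x_i-i\varepsilon)+\alpha_*(x_q-C)-\sum_i\beta_i(y_i-i\varepsilon)-\beta_*(y_q-C).$$
Let $\theta_j$ be the minimum of $S(T)-\sigma u_j(T)$ over traces admissible for $j$. The conclusion of Lemma 10 is
$$\frac1t\sum_j\theta_j\ge\Big(\rho-\frac{5\varepsilon}2\Big)\sum_i\beta_i-\frac{3\varepsilon}2\Big(\sigma+\sum_i\alpha_i\Big)-\Big(K+\frac\varepsilon2\Big)(\alpha_*+\beta_*).$$
Hence
$$\frac1t\sum_j\theta_j\ge\rho\,g(0+)-\frac34\int_0^{2\varepsilon}f-O_\rho(\varepsilon).\tag{15}$$

Now let $T$ be the trace of a uniform $k$-set $A$, and let $\zeta$ be an independent standard normal. Given a trace admissible for $j$, the event $S+\sigma\zeta\ge\theta_j$ has probability at least $\Phi(u_j(T))=a_j(T)-\varepsilon$. So every event $E$ determined by the trace satisfies
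$$\mu(\mathcal F_j\cap E)\le\mathbb P(E,\ S+\sigma\zeta\ge\theta_j)+4\varepsilon.\tag{16}$$

**The limit.** For fixed $\varepsilon$, the increments of the $x_i$ and $y_i$ converge jointly, in total variation, to independent $\mathrm{Poi}(\varepsilon)$ variables. Let $\varepsilon\to0$ slowly enough along the sequence. Then $S+\sigma\zeta$ is within $o(1)$ in total variation of
$$Z(f,g,\sigma)=\int f\,d\Pi-\int g\,d\Pi'+\sigma\zeta,$$
where $\Pi,\Pi'$ are independent compensated Poisson processes of rate one.

By Helly's selection theorem, we may assume that $f\to f_\infty$ and $g\to g_\infty$ almost everywhere, and that $g(0+)\to a$. Then $g_\infty\le a$, with equality on $(0,\rho)$. By Fatou's lemma, we may also assume that there are $d,\sigma_\infty\ge0$ with
$$\int_0^1f\to d+\int_0^1f_\infty,\qquad \sigma^2+\int_1^\infty f^2+\int_0^\infty g^2\to\sigma_\infty^2+\int_1^\infty f_\infty^2+\int_0^\infty g_\infty^2.$$
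In particular $\limsup\int_0^{2\varepsilon}f\le d$.

By (14), $f(s)$ and $g(s)$ are at most $(s-1)^{-1/2}$ for $s>1$. So in the characteristic function, the square mass escaping to infinity contributes a Gaussian factor. The mass of $f$ concentrating at $0$ contributes only the drift $-d$. Therefore
$$S+\sigma\zeta\ \Longrightarrow\ Z(f_\infty,g_\infty,\sigma_\infty)-d=Z-aN+\rho a-d.$$
Here $N\sim\mathrm{Poi}(\rho)$ counts the points of the second process in $(0,\rho)$. The variable $Z$ is independent of $N$, centered and infinitely divisible, with all jumps at least $-a$. By (14), $Z$, $a$ and $d$ do not all vanish.

Let $\max_j\theta_j\to\theta$; this limit is finite by (15), (16) and tightness. By (15), $\theta+d-\rho a\ge d/4$. By (16) and the portmanteau theorem,
$$\mathbb P(Z-aN\ge\theta+d-\rho a)\ge M.$$
This rules out $Z\equiv0$ with $a=0$, since then $d>0$. Theorem 7 leaves only two possibilities:

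1. $a=0$ and $Z\sim c(\mathrm{Poi}(1)-1)$ for some $c>0$;
2. $a>0$, $Z\equiv0$ and $\rho\le\rho_*<1/2$.

In both, $\mathbb P(Z-aN>0)<M$. Hence $d=0$ and $\theta=\rho a$. By (15), the average and the maximum of the $\theta_j$ now have the same limit. So $\theta_j\ge\rho a-o(1)$ for all but $o(t)$ indices $j$.

Uniqueness of the Lévy–Khintchine representation gives $\sigma_\infty=0$. It also gives $(f_\infty,g_\infty)=(c1_{(0,1)},0)$ in the first possibility and $(0,a1_{(0,\rho)})$ in the second. Since $d=\sigma_\infty=0$, we have $\sigma\to0$, and $f,g$ converge in the norms appearing in (14). Up to an error tending to zero in probability, $S+\sigma\zeta$ therefore equals
$$c\big(|A\cap[t-1]|-1\big)\qquad\text{or}\qquad a\big(\rho-|A\setminus[kt-1]|\big),$$
respectively. Applying (16) with $E=\{A\cap[t-1]=\emptyset\}$ or $E=\{A\not\subseteq[kt-1]\}$ gives the cover case or the clique case.

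### Proof of Proposition 9 when $k$ is constant

Put $\nu=k+\rho$. Fix a small $\varepsilon=1/q$, and let $x_i(A)=A(\lfloor i\varepsilon n\rfloor)$. Call $A\in\mathcal F_j$ admissible if $x_1(A)=0$, and assign to it the vector $((i-1)\varepsilon n/t-x_i(A))_{2\le i\le q}$. A sum with all coordinates positive would give (1). So Lemma 10, with $\eta=\varepsilon/2$, gives multipliers $\alpha_i$.

Put $f=\sum_i\alpha_i1_{(0,i\varepsilon]}$ and $S(A)=\sum_{v\in A}f(v/n)$. Let $\theta_j$ be the minimum of $S$ over admissible $A\in\mathcal F_j$. For large $t$,
$$\frac1t\sum_j\theta_j\ge\nu\sum_i\alpha_i\Big(i-\frac32\Big)\varepsilon=\nu\int_{3\varepsilon/2}^1f.$$
Normalize the right side to be $1$. For every event $E$,
$$\mu(\mathcal F_j\cap E)\le\mathbb P(E,\ S\ge\theta_j)+k\varepsilon.\tag{17}$$

Let $\varepsilon\to0$ slowly. We may assume that $f\to f_\infty$ almost everywhere, where $\int_0^1f_\infty\le1/\nu$, and that $\max_j\theta_j\to\theta\ge1$. For independent uniform $\xi_1,\dots,\xi_k\in(0,1)$, (17) gives
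$$\mathbb P\Big(\sum_if_\infty(\xi_i)\ge\theta\Big)\ge M.$$
By (C), $f_\infty$ is $1_{(0,1/\nu)}$ or $\frac1k1_{(0,k/\nu)}$, and in either case $\theta=1$. So $\theta_j\ge1-o(1)$ for all but $o(t)$ indices $j$.

Up to an error tending to zero in probability, $S$ equals $|A\cap[t-1]|$ or $|A\cap[kt-1]|/k$, respectively. Now (17) gives the required limit. In the second case $M=(k/\nu)^k$, which means that
$$1\ge\int_{\rho-1}^\rho(1+u/k)^{k-1}du\ge\Big(1+\frac{\rho-1/2}k\Big)^{k-1}.$$
Hence $\rho\le1/2$. ∎

## 6. A completion lemma

The next lemma finds a rainbow matching when almost all families are nearly complete and the few others are not too sparse.

**Lemma 11.** *Fix $0<c<1$. Consider a sequence of systems of shifted families $\mathcal G_1,\dots,\mathcal G_t\subseteq\binom{[L]}h$ with $t\to\infty$, $h\ge1$ and $ct\le L-ht\le t/c$. Let $0\le m=o(t)$, and suppose that*

1. *$\mu(\mathcal G_j)=1-o(1)$ uniformly for $j>m$;*
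2. *$\mu\{A\in\mathcal G_j:\min A>(1+c)(j-1)\}\ge cj/t$ for $1\le j\le m$.*

*Then some system in the sequence has a rainbow matching.*

*Proof.* Put $\Psi(A)=\max_{\ell\ge1}t(A(\ell)-1)_+/\ell$. If $\Psi(A)>\lambda$, then for some $i\ge1$ the set $A$ has at least $i+1$ elements below $it/\lambda$. Since $h/L\le1/t$, for $\lambda\ge2e$ we have
$$\mathbb P(\Psi>\lambda)\le\sum_{i\ge1}\frac{(i/\lambda)^{i+1}}{(i+1)!}\le\frac{2e^2}{\lambda^2}.$$
For $j\le m$, let $\mathcal G_j^\circ$ consist of the sets in condition 2 that satisfy $\Psi\le2e\sqrt{t/(cj)}$. Then $\mu(\mathcal G_j^\circ)\ge cj/(2t)$.

Put $\omega=4e\sqrt{m/(ct)}=o(1)$. Count the least element of each set separately from its other elements. Every choice of $A_j\in\mathcal G_j^\circ$ then satisfies
$$\sum_{j\le m}A_j(\ell)\le\min\Big\{m,\Big\lceil\frac\ell{1+c}\Big\rceil\Big\}+\lfloor\omega\ell\rfloor\le\ell\tag{18}$$
for all $\ell$, once $t$ is large. For the last inequality, consider $\ell<1/\omega$ and $\ell\ge1/\omega$ separately.

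We may assume that $h$ is constant or tends to infinity. If $h$ is constant, a proportion of the $h$-sets bounded away from zero lies in $(ht,L]$. For each $j>m$ choose such a set $A_j\in\mathcal G_j$. Then (18) gives (1), and we are done.

Now let $h\to\infty$. Put $K=3K(1/4)$, fix an integer $C>\max\{K,1/c\}$, and use ends of length $Ct$. We treat three groups of indices.

- For $j>m$, choose a trace consisting of exactly $2C$ points, all in $(ht,L]$, with conditional density $1-o(1)$ in $\mathcal G_j$. This is possible because traces of this form have total probability bounded away from zero. Put $\varepsilon_j=1/4$.
- For $th^{-3/2}<j\le m$, choose a trace of size at most $\sqrt h/2$ with conditional density at least $cj/(4t)$ in $\mathcal G_j^\circ$. This is possible because the size of a random trace has bounded fourth moment, so larger traces have probability $O(h^{-2})=o(j/t)$. Put $\varepsilon_j=cj/(8t)$.
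- For $j\le\min\{m,th^{-3/2}\}$, choose any $A_j\in\mathcal G_j^\circ$. The functions $W$ of the middle parts of these sets sum to at most $t/\sqrt h$.

In the second group, $\sum\varepsilon_j^{-1/2}=O(\sqrt{tm})=o(t)$ and $\Phi^{-1}(\varepsilon_j)\ge-\varepsilon_j^{-1/2}$. Since $\Phi^{-1}(3/4)>0.6$, Lemma 5 applies to the first two groups together, with $\delta=1/4$ and $R=(2+o(1))t$. So we can complete the traces to sets $A_j$ such that the functions $W$ of all $t$ middle parts sum to at most $Kt$.

For $\ell\le Ct$, only the indices $j\le m$ contribute to (1), so (18) applies. It also gives $\sum_jA_j(Ct)=o(t)\le Ct-Kt$. For $L-Ct\le\ell\le ht$, we have
$$\sum_jA_j(\ell)\le ht-2C(t-m)\le\ell-Kt.$$
Observation 6 covers the middle, and (1) is automatic for $\ell\ge ht$. Lemma 4 finishes the proof. ∎

## 7. Proof of Theorem 1

Take the sequence from the standing assumption and apply Proposition 9. Let $\mathcal E$ be the cover or the clique, according to the case. Put $\alpha_j=\mu(\mathcal F_j\setminus\mathcal E)$, and order the families so that $\alpha_1\ge\dots\ge\alpha_t$. Since $|\mathcal F_j|>|\mathcal E|$,
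$$\mu(\mathcal E\setminus\mathcal F_j)<\alpha_j.\tag{19}$$
The average $\bar\alpha$ of the $\alpha_j$ tends to zero. Put $m=\lceil\bar\alpha^{1/3}t+\sqrt t\,\rceil=o(t)$.

In each case we construct shifted $(k-1)$-uniform families $\mathcal G_j$ with no rainbow matching, on a ground set of a size allowed in Lemma 11. With $\delta_j=1-\mu(\mathcal G_j)$, they will have the following properties.

**(a)** $\delta_j\le6t\alpha_j/\min\{j-1,m\}$ for $j\ge2$.

**(b)** $\mu(\mathcal G_1)\ge\alpha_1/3$.

**(c)** Condition 2 of Lemma 11 holds for $2\le j\le m$, with a fixed $c>0$.

### The cover case

As in [8], consider links of the first $t$ points:
$$\mathcal G_j=\{B\subseteq(t,n]:B\cup\{t+1-j\}\in\mathcal F_j\}.$$
The ground set has $(k-1)t+r$ points, and $r/t\to\rho>0$. These families are shifted and have no rainbow matching. From $k\ge2$ and $kt\le n<(k+2)t$ we get
$$\frac1{6t}\le\frac kn\Big(1-\frac1t\Big)^{t-1}\le\frac{\binom{n-t}{k-1}}{\binom nk}\le\frac1t.\tag{20}$$

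If $B\notin\mathcal G_j$, then $B\cup\{v\}\in\mathcal E\setminus\mathcal F_j$ for each of the $j-1$ values $t+1-j\le v\le t-1$. Thus (19) and (20) give (a).

Let $I$ be an interval of length $o(t)$ with least element $t$. Let $\mathcal B$ consist of the members of $\mathcal G_j$ avoiding $I$. By shiftedness, at most $|I||\mathcal B|$ members of $\mathcal F_j\setminus\mathcal E$ meet $I$ exactly once. A member avoiding $I$ has all its $(k-1)$-subsets in $\mathcal B$, so there are at most $|\mathcal B|n/k$ such members. Since $|I|+n/k\le3t$, (20) gives
$$3\mu(\mathcal B)\ge\alpha_j-\mathbb P(|A\cap I|\ge2),\tag{21}$$
where $A$ is a uniform $k$-set. Taking $I=\{t\}$ proves (b).

For (c), let $2\le j\le m$ and take $I=[t,t+2j]$. If $\delta_j\le1/2$, then $\mu(\mathcal B)\ge1/2-o(1)$. Otherwise (a) gives $\alpha_j\ge j/(24t)$, while $\mathbb P(|A\cap I|\ge2)\le9j^2/t^2=o(j/t)$. Then (21) gives $\mu(\mathcal B)\ge j/(100t)$. Members of $\mathcal B$ avoid the first $2j$ points of the ground set, so (c) holds in either case.

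### The clique case

Put $L=kt-m-1$ and $v_j=\max\{kt+1-j,\,kt-m\}$, and let
$$\mathcal G_j=\{B\subseteq[L]:B\cup\{v_j\}\in\mathcal F_j\}.$$
If these shifted families had a rainbow matching, Lemma 4 would give one inside $[(k-1)t]$. Adding the point $kt+1-j\le v_j$ to its $j$th set would give a rainbow matching of the $\mathcal F_j$. So they have none.

Let $Q=\mu(\mathcal E)$. Since $\rho\le1/2$, we have $Q\ge e^{-1/2}-o(1)>0.6$. Each $B\notin\mathcal G_j$ gives $\min\{j-1,m\}$ members $B\cup\{v\}$ of $\mathcal E\setminus\mathcal F_j$, one for each $v_j\le v<kt$. Also $\binom L{k-1}=(1+o(1))|\mathcal E|/t$. By (19),
$$\delta_j\min\{j-1,m\}\le(1+o(1))\,t\alpha_j/Q.\tag{22}$$
This proves (a).

The density of a shifted family does not decrease on restriction to an initial segment. Indeed, if a uniform set contains the last point, replace that point by a uniformly chosen unused one; the result is uniform on the shorter segment.

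Apply this to the link $\{B\subseteq[v-1]:B\cup\{v\}\in\mathcal F_j\}$ for $v\ge kt$. Its restriction to $[L]$ lies in $\mathcal G_j$. Hence $\mathbb P(A\in\mathcal F_j\mid\max A=v)\le\mu(\mathcal G_j)$, and so
$$\alpha_j\le(1-Q)\,\mu(\mathcal G_j).\tag{23}$$
This proves (b).

For $2\le j\le m$, (22) and (23) give $(j-1)\delta_j\le0.7\,t\,\mu(\mathcal G_j)$. Thus either $\mu(\mathcal G_j)\ge0.1$ or $\mu(\mathcal G_j)\ge\frac97(j-1)/t$. The sets with least element at most $1.1(j-1)$ have density at most $1.1(j-1)/t$. Since $\frac97>1.1$, (c) follows.

### Conclusion

We have $\alpha_j\le\bar\alpha t/j$. By (a), $\delta_j\le6\bar\alpha t^2/m^2=o(1)$ for $j>m$, so condition 1 of Lemma 11 holds.

If $t\alpha_1$ is bounded away from zero along a subsequence, then (b) and (c) give condition 2. Lemma 11 then yields a rainbow matching of the $\mathcal G_j$, a contradiction.

It remains to treat $t\alpha_1\to0$. Here $\alpha_1>0$ by (19), and (a) gives
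$$\max_{j\ge2}\delta_j=o(1),\qquad\sum_{j\ge2}\delta_j=O\big(t\alpha_1(\log t+t/m)\big)=o(t^2\alpha_1).$$
Write $h=k-1$, and let $L$ be the size of the ground set of the $\mathcal G_j$. For an $h$-set $B$, let $\delta_j(B)$ be the proportion of the $h$-sets disjoint from $B$ that are missing from $\mathcal G_j$.

Every nontrivial eigenvalue of the normalized adjacency operator of the Kneser graph has absolute value at most $h/(L-h)\le1/(t-1)$. For uniform $B$, this gives $\mathbb E(\delta_j(B)-\delta_j)^2\le\delta_j/(t-1)^2$. By (b),
$$\mathbb E\Big[\sum_{j\ge2}(\delta_j(B)-\delta_j)^2\ \Big|\ B\in\mathcal G_1\Big]\le\frac{3\sum_{j\ge2}\delta_j}{(t-1)^2\alpha_1}=o(1).$$
Hence some $B\in\mathcal G_1$ has $\max_{j\ge2}\delta_j(B)=o(1)$.

Restrict $\mathcal G_2,\dots,\mathcal G_t$ to the complement of $B$. These $t-1$ families are shifted in the induced order and have density $1-o(1)$. The number of spare points is still $L-ht$. Lemma 11, with no exceptional indices, gives a rainbow matching of them. Adding $B$ gives a rainbow matching of all the $\mathcal G_j$. This contradiction proves Theorem 1. ∎

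## References

1. N. Alon, P. Frankl, H. Huang, V. Rödl, A. Ruciński, B. Sudakov, Large matchings in uniform hypergraphs and the conjectures of Erdős and Samuels, *J. Combin. Theory Ser. A* 119 (2012).
2. Y. Babichenko, M. Feldman, R. Holzman, V. V. Narayan, Fair division via quantile shares, *STOC* 2024.
3. F. Barthe, N. Huet, On Gaussian Brunn–Minkowski inequalities, arXiv:0804.0886.
4. C. Borell, Inequalities of the Brunn–Minkowski type for Gaussian measures, *Probab. Theory Related Fields* 140 (2008).
5. M. Cao, H. Liu, H. Zhang, A near-optimal linear range for the Erdős matching conjecture, arXiv:2608.19118.
6. C. Chi, S. Sun, Y. Wang, A proof of the Erdős matching conjecture for large matchings via sharp tail probability for sums of i.i.d. nonnegative random variables, arXiv:2610.16203.
7. P. Erdős, A problem on independent $r$-tuples, *Ann. Univ. Sci. Budapest. Eötvös Sect. Math.* 8 (1965).
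8. P. Frankl, Improved bounds for Erdős' matching conjecture, *J. Combin. Theory Ser. A* 120 (2013).
9. P. Frankl, A. Kupavskii, The Erdős matching conjecture and concentration inequalities, *J. Combin. Theory Ser. B* 157 (2022).
10. J. Gao, H. Lu, J. Ma, X. Yu, On the rainbow matching conjecture for 3-uniform hypergraphs, *Sci. China Math.* 65 (2022).
11. H. Huang, P.-S. Loh, B. Sudakov, The size of a hypergraph and its matching number, *Combin. Probab. Comput.* 21 (2012).
12. P. Keevash, N. Lifshitz, E. Long, D. Minzer, Global hypercontractivity and its applications, arXiv:2103.04604.
13. D. Kolupaev, A. Kupavskii, Erdős matching conjecture for almost perfect matchings, *Discrete Math.* 346 (2023).
14. A. Kupavskii, Rainbow version of the Erdős matching conjecture via concentration, *Combinatorial Theory* 3 (2023).
15. Ling, On Samuels' conjecture, arXiv:2608.18392.
16. H. Lu, Y. Wang, X. Yu, A better bound on the size of rainbow matchings, *J. Combin. Theory Ser. A* 195 (2023).
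17. A. Milojević, B. Sudakov, Perfect matchings in hypergraphs and Feige's inequality, arXiv:2610.10380.
18. E. Rio, Upper bounds for minimal distances in the central limit theorem, *Ann. Inst. Henri Poincaré Probab. Stat.* 45 (2009).
19. V. A. Vatutin, V. G. Mikhailov, Limit theorems for the number of empty cells in an equiprobable scheme for group allocation of particles, *Theory Probab. Appl.* 27 (1982).
20. *Thinned quantile shares are universally feasible*, arXiv:2605.04300.
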